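\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\epsilon}
\newcommand{\dpm}{\{1,-1\}}
\newcommand{\sign}{\mathrm{sign}}
\newcommand{\Inf}{\mathrm{Inf}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\tr}{\mathrm{tr}}

\title{Pseudorandom Generators for Polynomial Threshold Functions\\ with Seed Length within a Factor Two of Optimal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct an explicit pseudorandom generator for degree $d$ polynomial threshold functions on $\dpm^n$ with error $\eps$ and seed length
\[(2d-1)\log_2 n+(d\log\log n/\eps)^{O(1)}.\]
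Every such generator needs $d\log_2(n/d)-1$ bits. Our seed length is therefore within a factor $2-1/d+o(1)$ of optimal whenever $d/\eps\le(\log n)^c$, for an absolute constant $c>0$. For fixed $d$, the second term can be made polynomial in $\log\log n$ and $\log(1/\eps)$. In earlier generators for general $d$, the coefficient of $\log n$ grows with $1/\eps$ and at least exponentially with $d$.

The main step is a dimension reduction that spends only $\log_2 n$ bits on each variable of a typical monomial. A BCH code, which shares part of this seed, controls the remaining monomials.
\end{abstract}

\section{Introduction}

A polynomial threshold function (PTF) of degree $d$ is a function $f=\sign(P)$ on $\dpm^n$, where $P$ is a real multilinear polynomial of degree at most $d$ and $\sign(0)=1$. We ask how few random bits suffice to estimate the bias of every such function.

\begin{definition}
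A map $G:\{0,1\}^r\to\dpm^n$ is a pseudorandom generator (PRG) with error $\eps$ for a class of functions if $|\E f(G(s))-\E f(u)|\le\eps$ for every $f$ in the class, where $s$ and $u$ are uniform. Its seed length is $r$. It is explicit if it is computable in polynomial time.
\end{definition}

Meka and Zuckerman \cite{MZ} gave the first nontrivial PRG for PTFs of general degree, with seed length $(d/\eps)^{O(d)}\log n$. They also showed that $O(d\log n+\log(1/\eps))$ bits suffice non-explicitly. We bring the coefficient of $\log n$ down to $2d-1$, with no restriction on the weights of $P$. Logarithms are to base $2$, and we assume $n\ge16$ and $0<\eps\le1/2$.

\begin{theorem}\label{main}
Let $L=\log\log n$. There is an explicit PRG with error $\eps$ for degree $d$ PTFs with seed length
\[(2d-1)\log n+\min\left\{(dL/\eps)^{O(1)},\ \big(dL\log(1/\eps)\big)^{O(d^2)}\right\}.\]
The implied constants are absolute.
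\end{theorem}

A dimension count shows that the leading term is less than twice what is necessary.

\begin{theorem}\label{lower}
Every PRG with error $\eps$ for degree $d\le n$ PTFs has seed length at least $d\log(n/d)-1$.
\end{theorem}

Thus, for fixed $d$ and $\eps$, our sample space has $n^{2d-1+o(1)}$ points, and $\Omega(n^d)$ points are needed. The closest earlier constructions are the following.
\begin{enumerate}
\item On the cube, Kane \cite{Kane} obtained seed length $C_d\,\eps^{-O(1)}\log n$, where $C_d$ grows very quickly. For $d=2$, Kane and Rao \cite{KR} made the coefficient of $\log n$ subpolynomial in $1/\eps$. Kabanets and Lu \cite{KL} obtained $2^{O(\sqrt{d\log n})}\log^2(1/\eps)$.
\item For halfspaces, Gopalan, Kane and Meka \cite{GKM} obtained $O(\log(n/\eps)(\log\log(n/\eps))^2)$. For spherical caps, Karnin, Rabani and Shpilka \cite{KRS} obtained the optimal leading term $(1+o(1))\log n$.
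\item For Gaussian inputs, O'Donnell, Servedio, Tan and Kane \cite{OSTK} and Kelley and Meka \cite{KM} obtained $(d/\eps)^{O(1)}\log n$. Diakonikolas and Kane \cite{DK} recently showed that $\tilde O(d^2/\eps^2)$-wise independence suffices there.
\end{enumerate}

The natural target is seed length $(1+o(1))d\log n$, which Viola \cite{Viola} attained for polynomials of fixed degree over $\F_2$. We reach it only for $d=1$. For $d\ge2$ the gap between $d$ and $2d-1$ remains open.

\subsection{Outline of Constructions}

Call $\pi:\dpm^m\to\dpm^n$ a \emph{signed projection} if each output is an input or its negation. Composing with $\pi$ does not increase the degree of a PTF. Our main technical result is the following.

\begin{theorem}\label{reduction}
Let $\kappa=d\log(1/\eps)\log\log n$. For some $m\le\min\{n,2^{\kappa^{O(1)}}\}$ there is an explicit random signed projection $\pi:\dpm^m\to\dpm^n$, sampled with $(2d-1)\log n+\kappa^{O(1)}$ bits, such that $\pi(y)$ fools degree $d$ PTFs with error $\eps$ when $y$ is uniform.
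\end{theorem}

As in \cite{MZ}, we hash the coordinates into groups and compare the groups with uniform strings one at a time. We compress each group by a norm-preserving signed hash whose seed is one element of a field of size about $n$, plus a few more bits (Section~\ref{sec:jl}). Most monomials meet each group at most once. For these we show that $d$-wise independent seeds suffice, although the error terms involve up to $2d-1$ groups at once. This costs $d\log n$ bits. The other monomials have small total weight, so it is enough to preserve their second moment. A BCH code does this. It has $d$ coefficients, one of which is already in the seed, so it costs $(d-1)\log n$ more bits.

It remains to generate $y$. Since $m$ is small, any generator with seed length polylogarithmic in the dimension will do. Sections~\ref{sec:poly} and~\ref{sec:small} give two.

\begin{theorem}\label{inner}
There are explicit PRGs with error $\eps$ for degree $d$ PTFs with seed lengths (a) $(d\log n/\eps)^{O(1)}$ and (b) $(2\log(n/\eps))^{O(d^2)}$.
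\end{theorem}

Theorem~\ref{main} follows by applying Theorem~\ref{inner} in dimension $m$ and composing with $\pi$.

\paragraph{Conventions.} We use $C,c$ for positive absolute constants. Proving error $O(\eps)$ for small $\eps$ is enough, by rescaling. Adding a tiny positive constant to $P$, we may assume that $P$ has no zero on the cube. We write $\|P\|^2=\E P(u)^2$ and $\Inf_i(P)=\sum_{S\ni i}\hat P(S)^2$, and $\partial_U$ denotes the derivative in the variables of $U$. For a polynomial $F$ with values in a Euclidean space, the hypercontractive inequality \cite{OD} gives
\begin{equation}\label{hyp}
\E\|F(u)\|^4\le\Big(\sum_U3^{|U|}\|\hat F(U)\|^2\Big)^2 .
\end{equation}

\section{Signed Hashing with a Short Seed}\label{sec:jl}

Let $a=\lceil\log(n+1)\rceil$ and $\F=GF(2^a)$, and identify $[n]$ with a set of nonzero elements of $\F$. For $\ell\in\F$ put $\chi_\ell(i)=(-1)^{\Tr(\ell i)}$. Signs $z:\F\to\dpm$, a hash function $h:\F\to\{0,1\}^b$ and a frequency $\ell$ define a matrix $A$ by
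\[(Aw)_k=\sum_{i:\,h(i)=k}z(i)\chi_\ell(i)w_i .\]
Put $E=A^TA-I$. If $\ell$ is uniform then $\E E=0$.

\begin{theorem}\label{jl}
For $0<\eta\le1/2$ there are $b,r=O(\log^4(a/\eta))$ and explicit $z_\sigma,h_\sigma$, indexed by $\sigma\in\{0,1\}^r$, such that $\E_{\sigma,\ell}|w^TEw|\le\eta\|w\|^2$ for every $w$.
\end{theorem}

The proof follows Indyk's embedding \cite{Indyk}, which alternates extractors with an uncertainty principle (see also \cite{FHS,KRS}). Using linear extractors makes the resulting map a signed hash. Say that a distribution on $\F$ has \emph{deficiency} $\Delta$ if no point has probability above $2^{\Delta-a}$.

\begin{theorem}[\cite{RRV}; see \cite{CDS} for linearity]
For $0<\gamma\le1/2$ there is an integer $R=O(\log^3(a/\gamma))$ with the following property. For each integer $0\le\Delta<a-R$ there is an explicit random $\F_2$-linear map $\F\to\{0,1\}^{a-\Delta-R}$, sampled with $R$ bits, that sends every distribution of deficiency $\Delta$ to within expected statistical distance $\gamma/2$ of uniform.
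\end{theorem}

Let $V$ be the kernel of the map. If the map is not onto, its output is at distance at least $1/2$ from uniform, and we let $V$ be any subspace of dimension $\Delta+R$. If $\Delta\ge a-R$, let $V=\F$. In all cases $\dim V=\min(a,\Delta+R)$, and every distribution of deficiency $\Delta$, reduced modulo $V$, is within expected distance $\gamma$ of uniform.

\begin{lemma}\label{mub}
Identify $\{0,1\}^b$ with $GF(2^b)$, and let $\alpha$ be uniform among $D$ distinct elements of this field. Put $q_\alpha(k)=(-1)^{\Tr(\alpha k^3)}$. For a unit vector $v$, define the distribution $\mu_\alpha(e)=2^{-b}\big(\sum_kv_kq_\alpha(k)(-1)^{e\cdot k}\big)^2$. The points of probability above $\theta=D2^{1-b/2}$ have expected total mass at most $2/D$.
\end{lemma}
\begin{proof}
For each $\alpha$ there are at most $1/\theta$ such points $e$. The corresponding unit vectors $2^{-b/2}q_\alpha(k)(-1)^{e\cdot k}$ are orthogonal for equal $\alpha$. For different $\alpha$ their inner products are at most $2^{1-b/2}$ in absolute value, by Weil's bound. So their Gram matrix has norm at most $1+(D/\theta)2^{1-b/2}=2$, and the masses sum over $\alpha$ to at most $2$.
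\end{proof}

\begin{proof}[Proof of Theorem~\ref{jl}]
Let $J=\lceil\log a\rceil$, $\gamma=\eta/(4J+2)$ and $D=2^{\lceil\log(2/\gamma)\rceil}$. We may assume $R\ge2\log(2D)$. We may also assume $a>3R+2$, since otherwise $h$ can be the identity.

A unit vector $w$ defines the distribution $p_w(\ell)=2^{-a}\langle w,\chi_\ell\rangle^2$. For a subspace $V$ with basis $v_1,\dots,v_b$, put
\[h_V(i)=(\Tr(v_1i),\dots,\Tr(v_bi)),\qquad w^\ell_k=\sum_{h_V(i)=k}w_i\chi_\ell(i).\]
The inner products of $w$ with the characters in the coset $\ell+V$ form the Hadamard transform of $w^\ell$. Hence
\begin{equation}\label{coset}
p_w(\ell+V)=2^{b-a}\|w^\ell\|^2 .
\end{equation}

Suppose $p_w$ is within distance $\delta$ of deficiency $\Delta$. In one round, we sample $V$ for this $\Delta$, sample $\alpha$, and multiply $w$ by $q_\alpha\circ h_V$. This multiplies each $w^\ell$ by $q_\alpha$, so it preserves the mass of each coset. These masses are within expected distance $\delta+\gamma$ of uniform. Inside each coset the new distribution is of the kind in Lemma~\ref{mub}. Therefore the expected mass in excess of $2^{b-a}\theta$ per point is at most $\delta+2\gamma$. Since $b+\log\theta\le\lceil\Delta/2\rceil+R$, the new distribution is within expected distance $\delta+2\gamma$ of deficiency $\lceil\Delta/2\rceil+R$.

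Start with $\Delta=a$ and $\delta=0$. After $J$ rounds, $\Delta\le2R+2$. Let $z_\sigma$ be the product of the signs used. Sample one more $V$ and let $h_\sigma=h_V$. None of these choices depends on $w$. The final coset masses are within expected distance $(2J+1)\gamma$ of uniform, so \eqref{coset} gives $\E\big|\|Aw\|^2-1\big|\le\eta$. Finally $b\le3R+2$ and $r=O(JR)$.
\end{proof}

\begin{corollary}\label{jlmat}
For fixed matrices $X,Y$ we have $\E\|XEY^T\|_F\le2\eta\|X\|_F\|Y\|_F$.
\end{corollary}
\begin{proof}
Polarization gives $\E|v^TEw|\le\eta\|v\|\|w\|$. For independent standard Gaussian vectors $\xi,\xi'$ and any matrix $M$, we have $\E|\xi^TM\xi'|\ge\frac2\pi\|M\|_F$. Take $M=XEY^T$, $v=X^T\xi$ and $w=Y^T\xi'$.
\end{proof}

\section{Main Generator Construction}

The parameters are $\eta$ and a power of two $t$, both fixed in Section~\ref{sec:arb}. Let $b,r$ be as in Theorem~\ref{jl} and put $m=t2^b$. If $m>n$ we take $\pi$ to be the identity instead. So we may assume $t\le n$ and regard $[t]$ as a subset of $\F$. We sample the following independently.
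\begin{enumerate}
\item A function $g:[n]\to[t]$, whose fibers we call \emph{groups}. We view $i$ as a polynomial of degree less than $a$ over $\F_2$ and evaluate it at a random point of $GF(t)$. Two coordinates collide with probability at most $\rho=a/t$.
\item Uniform $\lambda_0,\dots,\lambda_{d-1}\in\F$. Group $j$ gets the frequency $\ell_j=\sum_k\lambda_kj^k$.
\item Uniform, $d$-wise independent strings $\sigma_1,\dots,\sigma_t\in\{0,1\}^r$.
\item Uniform $\mu_1,\dots,\mu_{d-1}\in\F$.
\end{enumerate}
Index $y\in\dpm^m$ by $[t]\times\{0,1\}^b$, and define $x=\pi(y)$ by
\begin{equation}\label{gen}
x_i=(-1)^{\Tr(\mu_1i^3+\mu_2i^5+\dots+\mu_{d-1}i^{2d-1})}\ \chi_{\ell_j}(i)\,z_{\sigma_j}(i)\ y_{j,\,h_{\sigma_j}(i)},\qquad j=g(i).
\end{equation}
The seed length is $(2d-1)a+O(d(r+\log t))$. Call $(\sigma_j,\ell_j)$ the \emph{seed of group $j$}. We use two properties.
\begin{enumerate}
\item[(P1)] For fixed $g$ and $\mu$, the seeds of any $d$ groups are independent and uniform.
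\item[(P2)] For fixed $g$, $\sigma$ and $y$, the bits $x_i$ are uniform and $2d$-wise independent.
\end{enumerate}
Property (P2) holds because $x_i$ contains the factor $(-1)^{\Tr(\lambda_0i+\mu_1i^3+\dots+\mu_{d-1}i^{2d-1})}$, which is the BCH construction of \cite{ABI}.

\section{Dimension Reduction for PTFs}

We first treat polynomials whose weight is spread over the groups. We then reduce the general case to this one by restrictions.

\subsection{Transversal Polynomials}

Fix $g$ and $\mu$. Call $Q$ \emph{transversal} if each of its monomials has at most one variable in each group. Let $I_j$ be the sum of $\hat Q(S)^2$ over the sets $S$ that meet group $j$.

\begin{theorem}\label{transversal}
Let $Q$ be transversal of degree at most $d$, with $\|Q\|\le1$. Let $|\psi''|,|\psi''''|\le1$. Then
\[|\E\psi(Q(x))-\E\psi(Q(u))|\le C\Big(9^d\sum_jI_j^2+d^2t^d\sqrt\eta\Big).\]
\end{theorem}

We absorb the first factor of \eqref{gen} into the coefficients of $Q$. The part of $x$ in group $j$, written $x_j$ in this subsection, is then $A_j^Ty_j$, where $A_j$ is the matrix of Section~\ref{sec:jl} restricted to the columns of the group. Put $E_j=A_j^TA_j-I$.

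A \emph{hybrid} replaces some of the $x_j$ by independent uniform strings. In any hybrid, given all the seeds, the $x_j$ are independent and symmetric, with covariance $\Sigma_j=A_j^TA_j$ or $\Sigma_j=I$. For a set $U$ of groups, put $x_U=\bigotimes_{j\in U}x_j$ and $\Sigma_U=\bigotimes_{j\in U}\Sigma_j$.

\begin{lemma}\label{cov}
If $|U|\le d$, the seeds in $U$ are independent and uniform, and $X$ is a fixed matrix, then
$\E\|X\Sigma_UX^T-XX^T\|_F\le2d\eta\|X\|_F^2$.
\end{lemma}
\begin{proof}
Change the tensor factors from $I$ to $\Sigma_j$ one at a time. The step for group $j$ is zero or has the form $\sum_kX_kE_jX_k^T$. Here the $X_k$ are the slices of $X$ after the earlier matrices $A^T$ have been applied. They are independent of $E_j$, and $\E\sum_k\|X_k\|_F^2=\|X\|_F^2$ because $\E A^TA=I$. Apply Corollary~\ref{jlmat} to each slice.
\end{proof}

The next quantity involves up to $2d-1$ groups. The proof bounds it by terms that each involve at most $d$.

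\begin{lemma}\label{cross}
Let $U,U'$ be sets of at most $d-1$ groups, neither containing $j$. For fixed matrices $Y,Y'$, let $v=Yx_U$ and $v'=Y'x_{U'}$. In any hybrid,
\[\E|v^TE_jv'|\le8\sqrt{d\eta}\,\|Y\|_F\|Y'\|_F .\]
\end{lemma}
\begin{proof}
Let $W=U\cap U'$. Write $v=Xx_{U\setminus W}$ and $v'=X'x_{U'\setminus W}$, where $X,X'$ depend only on $x_W$. Then $\E\|X\|_F^2=\|Y\|_F^2$, and likewise for $X'$. Let $B$ be $A_j$ stacked on $I$, and let $J=\mathrm{diag}(I,-I)$, so that $E_j=B^TJB$. Put
\[\Gamma=BX\Sigma_{U\setminus W}X^TB^T,\qquad \bar\Gamma=BXX^TB^T,\]
and define $\Gamma',\bar\Gamma'$ in the same way. Given $x_W$ and all the seeds, $v$ and $v'$ are independent. So the conditional second moment of $v^TE_jv'$ is
\[\tr(J\Gamma J\Gamma')\le\|X^TE_jX'\|_F^2+\|\Gamma-\bar\Gamma\|_F\|\Gamma'\|_F+\|\bar\Gamma\|_F\|\Gamma'-\bar\Gamma'\|_F .\]
By (P1), the seeds in $U\cup\{j\}$ are independent, and so are those in $U'\cup\{j\}$. Corollary~\ref{jlmat} gives $\E\|X^TE_jX'\|_F\le2\eta\|Y\|_F\|Y'\|_F$. Lemma~\ref{cov}, applied to $BX$, gives $\E\|\Gamma-\bar\Gamma\|_F\le4d\eta\|Y\|_F^2$. Also $\E\|\Gamma'\|_F\le\E\,\tr\,\Gamma'=2\|Y'\|_F^2$. The two factors of the last term are bounded in the same way.

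Now take square roots term by term and use $\E\sqrt{ZZ'}\le\sqrt{\E Z\,\E Z'}$, which needs no independence. The result is $(2\eta+2\sqrt{8d\eta})\|Y\|_F\|Y'\|_F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{transversal}]
Replace the groups by uniform strings one at a time. At step $j$, write $Q=Q_0+\langle v,x_j\rangle$, where $Q_0$ and $v$ do not involve group $j$. Then $v=\sum_UY_Ux_U$, a sum over at most $t^{d-1}$ sets $U$, and $\sum_U\|Y_U\|_F^2=I_j$.

Fix the seeds. For either distribution of $x_j$, the variable $s=\langle v,x_j\rangle$ is symmetric given the other groups. Therefore
\[\Big|\E\psi(Q_0+s)-\E\Big[\psi(Q_0)+\tfrac12\psi''(Q_0)v^T\Sigma_jv\Big]\Big|\le\E\min(s^2,s^4)\le\min(I',9^dI'^2),\]
where $I'$ is the second moment of $s$ given the seeds, and the last step uses \eqref{hyp}. The right side is at most $4\cdot9^dI_j^2+2|I'-I_j|$.

Now average over the seeds. Different sets $U$ contribute orthogonally to $s$, so Lemma~\ref{cov} gives $\E|I'-I_j|\le2d\eta I_j$. The second-order terms for the two distributions of $x_j$ differ by at most $\frac12\E|v^TE_jv|$. By Lemma~\ref{cross} and Cauchy--Schwarz, this is at most $4\sqrt{d\eta}\,t^{d-1}I_j$. Sum over $j$, using $\sum_jI_j\le d$.
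\end{proof}

\subsection{Restrictions of PTFs}

We need a crude form of the regularity lemmas of \cite{DSTW,HKM}. Call $P$ \emph{$\tau$-regular} if $\Inf_i(P)\le\tau\|P\|^2$ for all $i$. The norm here includes the constant term.

\begin{lemma}\label{tree}
For $P$ of degree $d$, there is a decision tree of expected depth at most $8d9^d/\tau$ such that the restriction of $P$ to every leaf is $\tau$-regular.
\end{lemma}
\begin{proof}
We work in phases. At the start of a phase, normalize the current polynomial to have norm $1$. Then query variables of influence above $\tau/2$ for as long as there are any. The total influence starts at most $d$, and each query lowers it by more than $\tau/2$ in expectation. So a phase makes at most $2d/\tau$ queries in expectation.

The squared norm $Z$ at the end of the phase has $\E Z=1$, and $\E Z^2\le9^d$ by \eqref{hyp}. By the Paley--Zygmund inequality, $Z\ge1/2$ with probability at least $9^{-d}/4$. In that case the polynomial is $\tau$-regular and we stop. Otherwise we start a new phase.
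\end{proof}

We also use two standard facts about a multilinear $P$ of degree $d$ with $\|P\|=1$, where $\xi$ is a standard Gaussian vector. Carbery and Wright \cite{CW} proved $\Pr[|P(\xi)|\le\alpha]\le Cd\alpha^{1/d}$. The invariance principle \cite{MOO} gives
$|\E\psi(P(\xi))-\E\psi(P(u))|\le9^d\|\psi''''\|_\infty\sum_i\Inf_i(P)^2$.
Together they show that, if $P$ is $\tau$-regular,
\begin{equation}\label{anti}
\Pr[|P(u)|\le\alpha]\le C\big(d\alpha^{1/d}+\alpha^{-4}9^dd\tau\big).
\end{equation}

\subsection{Arbitrary PTFs}\label{sec:arb}

\begin{proof}[Proof of Theorem~\ref{reduction}]
Set
\[\alpha=(\eps/d)^d,\qquad\zeta=\eps\alpha^4,\qquad\tau=\frac{\zeta}{d9^d},\qquad K=\Big\lceil\frac{8d9^d}{\tau\eps}\Big\rceil .\]
Let $t$ be the least power of two for which $\rho=a/t\le\zeta^2/(9^dd^2(K+1)^{d+2})$, and let $\eta=(\zeta/(d^2t^d))^2$. Then $\log t$ and $\log(1/\eta)$ are $\kappa^{O(1)}$. This gives the stated bounds on $m$ and on the seed length.

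Let $f=\sign(P)$ and take the tree of Lemma~\ref{tree}. Leaves of depth above $K$ have uniform measure at most $\eps$. Fix any other leaf. Let $H$ be its set of queried variables, $\mathcal L$ the event of reaching it, and $P'$ the restricted polynomial, normalized so that $\|P'\|=1$. We show that for each $e\in\dpm$,
\begin{equation}\label{leaf}
\Pr[x\in\mathcal L,\ f(x)=e]\ge2^{-|H|}\big(\Pr[f(u)=e\mid u\in\mathcal L]-O(\eps)\big).
\end{equation}
Summing over the leaves gives $\Pr[f(x)=e]\ge\Pr[f(u)=e]-O(\eps)$ for both values of $e$, which proves the theorem.

Write $P'=Q+R$, where $Q$ consists of the monomials that meet each group at most once and avoid the groups $g(H)$. The collision bound for $g$ gives
\begin{equation}\label{hash}
\E_g\|R\|^2\le\rho(d^2+dK),\qquad \E_g\sum_jI_j(Q)^2\le d\tau+\rho d^2 .
\end{equation}
Also $g$ is injective on $H$ except with probability $K^2\rho\le\eps$.

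Fix an injective $g$. For every seed, the bits of $x$ in $H$ are signed copies of $|H|$ distinct bits of $y$, which we call special. So $\Pr[x\in\mathcal L]=2^{-|H|}$. Moreover, conditioning on $x\in\mathcal L$ does not change the joint law of the seed and the non-special bits. In particular it does not change the law of $Q(x)$.

To bound $R(x)$, fix $\sigma$ and sort the monomials of $R$ by the set $J$ of special bits that they contain an odd number of times. This writes $R(x)=\sum_Jy^JR_J$ with at most $(K+1)^d$ terms, where $R_J$ does not involve the special bits. By (P2), $\sum_J\E R_J^2=\|R\|^2$. Hence
\begin{equation}\label{rem}
\E[R(x)^2\mid x\in\mathcal L]\le(K+1)^d\|R\|^2 .
\end{equation}

Choose a smooth $\psi$ with $1[es\ge\alpha]\le\psi(s)\le1[es>0]$ whose first four derivatives are $O(\alpha^{-4})$. By Theorem~\ref{transversal} and \eqref{rem},
\[\big|\E[\psi(P'(x))\mid x\in\mathcal L]-\E\psi(P'(u))\big|\le C\alpha^{-4}\Big(9^d\sum_jI_j(Q)^2+d^2t^d\sqrt\eta+(K+1)^{d/2}\|R\|\Big).\]
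By \eqref{hash} and the choice of parameters, the right side has expectation $O(\alpha^{-4}\zeta)=O(\eps)$ over $g$. By \eqref{anti}, $\E\psi(P'(u))\ge\Pr[f(u)=e\mid u\in\mathcal L]-O(\eps)$. This proves \eqref{leaf}.
\end{proof}

\section{PRGs with Polynomial Dependence on the Degree}\label{sec:poly}

We now prove Theorem~\ref{inner}(a). Both parts of that theorem use the scheme of Ajtai and Wigderson \cite{AW}. There are $\lceil\ln(n/\eps)/p\rceil$ independent rounds. Each round draws a set $B$ that contains each coordinate with probability $p$, and independently a string $z$. The unassigned coordinates in $B$ receive their values from $z$. With probability at least $1-\eps$ every coordinate is assigned, and any others are set to $1$. By a hybrid argument it suffices to bound the error of one round, with the earlier rounds fixed and the coordinates left over by this round uniform.

As in the Gaussian analyses of \cite{OSTK,KM}, we smooth $\sign(P)$ by comparing $P$ with a local norm made of its derivatives. On the cube a single variable can change this norm by an arbitrary factor, and much of the work goes into handling this.

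In this section, polynomials take values in a Euclidean space and are nonzero at every point of the cube. A \emph{$\lambda$-random} subset contains each element independently with probability $\lambda$.

\subsection{Random Restrictions of Polynomials}

Part (a) of the next lemma is a vector form of Grebennikov's dimension argument for rational functions \cite{Greb}, which is related to the proof of the Gotsman--Linial conjecture \cite{OAI}. Part (b) lets us handle arbitrary weights.

\begin{lemma}\label{edge}
Let $M$ be odd, let $\Lambda$ have degree $d$ on $\dpm^M$, and let $(x,y)$ be a random edge of the cube. Then
\[\text{(a) }\ \E\sin^2\angle(\Lambda(x),\Lambda(y))\le\frac{Cd}{\sqrt M},\qquad\text{(b) }\ \Pr\Big[\Big|\ln\frac{\|\Lambda(x)\|}{\|\Lambda(y)\|}\Big|>M^2\Big]\le\frac{Cd}{\sqrt M}.\]
\end{lemma}
\begin{proof}
Let $V_k$ be the space of scalar polynomials of degree at most $k=(M-1)/2$, and let $\Pi$ be the orthogonal projection onto it. On an edge, $\Pi(x,y)=2^{-M}\binom{M-1}{k}\ge c/\sqrt M$. So for $\varphi\ge0$, the average of $\varphi$ over edges is at most $C2^{-M}\sum_{x,y}\Pi(x,y)^2\varphi(x,y)$. Put $Q=\|\Lambda\|^2$. The subspace $QV_{k-2d}\subseteq V_k$ has codimension $\nu\le Cd2^M/\sqrt M$.

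(a) Let $G_e$ range over the entries of $\Lambda\Lambda^T/Q$. Then $\sum_eG_e^2=1$, and $\sum_e(G_e(x)-G_e(y))^2$ is twice the squared sine. The map $q\mapsto((I-\Pi)G_eq)_e$ on $V_k$ has norm at most $1$ and vanishes on $QV_{k-2d}$. Hence
\[\sum_{x,y}\Pi(x,y)^2\sin^2\angle(\Lambda(x),\Lambda(y))=\tfrac12\sum_e\|\Pi G_e-G_e\Pi\|_F^2=\sum_e\|(I-\Pi)G_e\Pi\|_F^2\le\nu .\]

(b) Let $\Pi'$ be the projection onto $QV_k$. Since $V_k\cap QV_k\supseteq QV_{k-2d}$, we have $\|\Pi-\Pi'\|_F^2\le2\nu$. By Markov's inequality it therefore suffices to show
\begin{equation}\label{pl}
\sum_{x,y}\Pi'(x,y)^2\,|\ln Q(x)-\ln Q(y)|\le M2^M .
\end{equation}

Let $F$ be the $2^M\times N$ matrix of the characters spanning $V_k$. Put $w=Q^2$ and $w(I)=\prod_{x\in I}w(x)$. Choose a row basis $I$ of $F$ with probability proportional to $\det(F_I)^2w(I)$. By Cauchy--Binet, $\Pr[x\in I]=\Pi'(x,x)$.

Let $I^*$ be the basis chosen greedily in decreasing order of $w$. Its determinant is a nonzero integer, so the normalizing constant is at least $w(I^*)$. Hence $\E[w(I^*)/w(I)]\le\det(F^TF)=2^{MN}$, and by Jensen's inequality $\E\ln(w(I^*)/w(I))\le M2^M$.

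Let $Z_\theta=\{x:\ln w(x)>\theta\}$, and let $\Pi'_\theta$ be the principal submatrix of $\Pi'$ on $Z_\theta$. The greedy basis has exactly $\mathrm{rank}\,\Pi'_\theta$ points in $Z_\theta$. So
\[\E\ln\frac{w(I^*)}{w(I)}=\int(\mathrm{rank}\,\Pi'_\theta-\tr\,\Pi'_\theta)\,d\theta\ \ge\int\tr\big(\Pi'_\theta-(\Pi'_\theta)^2\big)\,d\theta=\int\sum_{x\in Z_\theta,\,y\notin Z_\theta}\Pi'(x,y)^2\,d\theta .\]
The last integral is the left side of \eqref{pl}.
\end{proof}

\begin{lemma}\label{noise}
Let $\Lambda$ have degree $d$ on $\dpm^n$. Let $u'$ be obtained from a uniform $u$ by resampling a $\lambda$-random set. For $0<\gamma\le1$,
\[\Pr\big[\|\Lambda(u)-\Lambda(u')\|>\gamma\|\Lambda(u)\|\big]\le Cd\gamma^{-2}\lambda^{1/12}.\]
\end{lemma}
\begin{proof}
Lemma~\ref{edge} also holds when the edge is replaced by a uniform point and a copy of it with a $1/M$-random set resampled. To see this, split the coordinates randomly into $M$ blocks, and let the $j$th new variable choose between two uniform strings on block $j$.

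Let $M$ be the largest odd integer with $M^6\le1/\lambda$. After fixing the coordinates outside a $\lambda M^6$-random set, we may assume $\lambda=M^{-6}$. Choose a $1/M$-random set $S$, and let the resampled set be an $M^{-5}$-random subset of $S$. Let $u''$ be $u$ with all of $S$ resampled independently. By (b), the ratio $\|\Lambda(u)\|/\|\Lambda(u'')\|$ lies in $[e^{-M^2},e^{M^2}]$ except with probability $Cd/\sqrt M$.

Put $\theta=e^j\|\Lambda(u'')\|$, where $j$ is a uniform integer in $[-M^2,M^2]$. When the ratio is in range, $\theta\le\|\Lambda(u)\|\le e\theta$ with probability at least $1/(3M^2)$. If also the event of the lemma occurs, then
\[\sin^2\angle\big((\theta,\Lambda(u)),(\theta,\Lambda(u'))\big)\ge\frac{\theta^2\|\Lambda(u)-\Lambda(u')\|^2}{(\theta^2+\|\Lambda(u)\|^2)(\theta^2+\|\Lambda(u')\|^2)}\ge c\gamma^2 .\]
Given $S$, $u''$ and $j$, apply (a) inside $S$ with $M^5$ blocks. It bounds the expectation of the left side by $CdM^{-5/2}$. So the probability in the lemma is at most $Cd\gamma^{-2}M^{-1/2}$.
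\end{proof}

For a scalar polynomial $P$ of degree $d$ and $T\subseteq[n]$, define
\[\Lambda_T(x)=(\partial_WP(x))_{W\subseteq T}.\]
This vector includes $P(x)$ itself, at $W=\emptyset$.

\begin{lemma}\label{jet}
For some $\lambda=(\eps/d)^{O(1)}$, independent of $P$, a $\lambda$-random set $T$ satisfies
$\Pr_{T,u}[\|\Lambda_T(u)\|>2|P(u)|]=O(\eps)$.
\end{lemma}
\begin{proof}
Let $S$ be $\sigma$-random and let $T$ be a $1/d$-random subset of $S$, so that $\lambda=\sigma/d$. Let $Q$ be the restriction of $P$ to $S$ given by $u$, normalized so that $\|Q\|=1$, and let $v$ be its variance. We first show that $\Pr[v\ge\eps]\le\eps$ for $\sigma=(\eps/Cd)^C$.

Let $\Lambda(u)$ be the restriction of $P$ to $S\setminus T$, viewed as a vector in $L^2$. Let $u'$ be $u$ with $T$ resampled. Fix $Q$ with $v\ge\eps$, scale $\Lambda$ by the same factor as $Q$, and put
\[m_1=\sum_{U\cap T\ne\emptyset}\hat Q(U)^2,\qquad m_3=\sum_U3^{|U\cap T|}\hat Q(U)^2 .\]
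Over the choice of $T$ we have $\E m_1\ge\eps/d$ and $\E m_3\le(1+2/d)^d\le8$, and always $m_1\le1$. So with probability at least $\eps/4d$, both $m_1\ge\eps/2d$ and $m_3\le32d/\eps$.

For such $T$, the variable $Y=\|\Lambda(u)-\Lambda(u')\|^2$ has $\E Y=2m_1$, and $\E Y^2\le16m_3^2$ by \eqref{hyp}. By Paley--Zygmund, $Y\ge m_1$ with probability at least $c(\eps/d)^4$. Also $\E\|\Lambda(u)\|^2=1$. Using Markov's inequality, we conclude that given $Q$, the event $Y>c(\eps/d)^5\|\Lambda(u)\|^2$ has probability at least $c(\eps/d)^5$.

On the other hand, given $S\setminus T$, the set $T$ is a random subset of the other coordinates with density at most $\sigma$. So Lemma~\ref{noise} bounds the overall probability of that event by $Cd(d/\eps)^5\sigma^{1/12}$. This proves the claim.

Now fix $Q$ with $v<\eps$. Then $|Q(u)|\ge1/2$ except with probability $O(\eps)$. Moreover,
\[\E\sum_{\emptyset\ne W\subseteq T}(\partial_WQ(u))^2=\sum_U\big((1+1/d)^{|U|}-1\big)\hat Q(U)^2\le2v .\]
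So this sum is at most $3/4$ except with probability $O(\eps)$, and the lemma follows.
\end{proof}

\subsection{The Error of One Round}

Fix a smooth function $\phi$ and a unit vector $e$, and put $\Phi(v)=\phi(\langle v,e\rangle/\|v\|)$. Constants may now depend on $\phi$. Let $D=400d$. For a polynomial $\Lambda$ of degree $d$ on $\dpm^B$ and a point $u$, define
\[b_U=\|\partial_U\Lambda(u)\|^2,\qquad\beta_U=\frac{b_U}{\sum_{W\subseteq U}b_W},\qquad\Theta(u)=\sum_{i\ne j}\beta_i\beta_j+\sum_{|U|\ge2}(2D)^{|U|}\beta_U .\]
Every term of $\Theta$ involves at least two coordinates, so one influential variable alone does not make it large.

\begin{lemma}\label{round}
If $z$ is $(4d+1)$-wise independent, then $|\E\Phi(\Lambda(z))-\E\Phi(\Lambda(u))|\le CD^2\,\E\Theta(u)$.
\end{lemma}
\begin{proof}
For a polynomial $F$ of degree $d$, put $J_k^F(u)=\sum_{|U|\ge k}D^{|U|}\|\partial_UF(u)\|^2$. The vector $(D^{|U|/2}\partial_UF(u))_{|U|\ge k}$ has a mean of squared norm $J_k^F(0)$. Its variance is at most
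\[\sum_{|S|\ge k}\big((D+1)^{|S|}-D^{|S|}\big)\|\hat F(S)\|^2\le J_k^F(0)/200 .\]
By Chebyshev's inequality,
\begin{equation}\label{conc}
\Pr\big[J_k^F(u)\ge J_k^F(0)/4\big]\ge0.98 .
\end{equation}

\emph{Step 1: fix one variable.} Let $i$ maximize $\|\hat\Lambda(\{i\})\|$. Fix a value of the $i$th variable and let $F$ be the restriction of $\Lambda$. Put $\alpha=\min(1,J_1^F(0)/\|F(0)\|^2)$, with $\alpha=1$ if $F(0)=0$.

Since $\Phi$ is bounded, smooth and homogeneous of degree zero, $\Phi(F(0)+s)$ differs from its cubic Taylor polynomial in $s$ by at most $C\|s\|^4/\|F(0)\|^4$. Take $s=F-F(0)$. The Taylor polynomial and this error bound have degree at most $4d$ in the bits. So by \eqref{hyp}, the conditional error is at most $C\alpha^2$.

Take the value of the $i$th variable with the larger $\alpha$. It remains to show $\alpha^2\le CD^2\E\Theta$. By \eqref{conc} and Markov's inequality for $\|F(u)\|^2$, with probability at least $0.97/2$ the point $u$ has this value and satisfies
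\begin{equation}\label{big}
\sum_{\emptyset\ne U\not\ni i}D^{|U|}b_U/b_\emptyset\ge\alpha/800 .
\end{equation}

\emph{Step 2: the variable $i$ has nearly the largest derivative at $u$.} The gradient of $\Lambda$ has variance $\sum_{|S|\ge2}|S|\,\|\hat\Lambda(S)\|^2\le J_2^\Lambda(0)/D$. By Markov's inequality and \eqref{conc}, with probability at least $0.97$ its squared distance from its mean is at most $J_2^\Lambda(u)$. Then the choice of $i$ gives
\begin{equation}\label{pivot}
\max_jb_j\le2b_i+8J_2^\Lambda(u).
\end{equation}

\emph{Step 3: a pointwise bound.} With probability at least $0.45$, both \eqref{big} and \eqref{pivot} hold. We show that $\alpha^2\le CD^2\Theta(u)$ at every such point. We may assume $b_\emptyset=1$ and $\Theta\le1/100$.

Then $\beta_W<2^{-|W|}$ whenever $|W|\ge2$. So the largest $b_W$ with $W\subseteq U$ has $|W|\le1$, and
\begin{equation}\label{bu}
b_U\le2^{|U|}\beta_U\max\big(1,\max_{j\in U}b_j\big).
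\end{equation}
Hence $J_2^\Lambda(u)\le\Theta(1+\max_jb_j)$, and \eqref{pivot} gives $\max_jb_j\le4b_i+16\Theta$. Since $\beta_j=b_j/(1+b_j)$, it follows that $\beta_j\le4\beta_i+16\Theta$ for all $j$.

Let $s=\sum_{j\ne i}\beta_j$. Expanding $s^2$ and applying the last bound to the diagonal terms gives $s^2\le2\Theta+16\Theta s$. So $s^2\le7\Theta$. In particular $b_j\le2\beta_j\le1$ for $j\ne i$. By \eqref{bu}, the left side of \eqref{big} is at most $2Ds+\Theta\le CD\sqrt\Theta$.
\end{proof}

\begin{lemma}\label{exchange}
Fix $x$, let $T$ be $\lambda$-random, and form $\beta_U$ from $\Lambda_T$ at $x$. Then
\[\E_T\sum_{|U|=k}\beta_U\le(d/\lambda)^k,\qquad\E_T\sum_{i\ne j}\beta_i\beta_j\le4(d/\lambda)^2 .\]
\end{lemma}
\begin{proof}
Put $c_S=(\partial_SP(x))^2$, which is zero for $|S|>d$, and $N(T)=\sum_{S\subseteq T}c_S$. Then $b_U=\sum_{U\subseteq S\subseteq T\cup U}c_S$ and $\sum_{W\subseteq U}b_W\ge N(T\cup U)$. So
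\[\beta_U\le\bar\beta_U(T):=b_U/N(T\cup U).\]
The right side depends only on $T\cup U$, which has the law of $T$ conditioned on containing $U$. Hence $\E\bar\beta_U(T)=\lambda^{-k}\E[1_{U\subseteq T}\,\bar\beta_U(T)]$. For every $T$, the sum of $\bar\beta_U(T)$ over $k$-subsets $U$ of $T$ is at most $\binom dk$. This proves the first bound.

For the second, suppose $b_i\ge b_j$. Adding $j$ to $T$ increases $b_i$ by some $\delta\ge0$, and increases $N(T\cup\{i\})$ by at most $\delta+b_j$. Since $b_j\le b_i\le N(T\cup\{i\})$, we get $\bar\beta_i(T)\le2\bar\beta_i(T\cup\{j\})$. Therefore
\[\E\sum_{i\ne j}\beta_i\beta_j\le4\,\E\sum_j\bar\beta_j(T\cup\{j\})\sum_i\bar\beta_i(T\cup\{j\})=\frac4\lambda\,\E\Big[\sum_{j\in T}\bar\beta_j(T)\sum_i\bar\beta_i(T)\Big]\le\frac{4d}{\lambda}\cdot\frac d\lambda .\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{inner}(a)]
In each round let $B$ be $2d$-wise independent, with $p$ a power of $1/2$, and let $z$ be $(4d+1)$-wise independent. Take $\lambda$ from Lemma~\ref{jet}. Fix smooth functions $\phi^-\le\sign\le\phi^+$ with values in $[-1,1]$ that agree with $\sign$ outside $(-1/2,1/2)$, and put
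\[f^\pm(x)=\E_T\,\phi^\pm\big(P(x)/\|\Lambda_T(x)\|\big).\]
Then $f^-\le f\le f^+$ everywhere, and $\E[f^+(u)-f^-(u)]=O(\eps)$ by Lemma~\ref{jet}. So it suffices to fool $f^\pm$.

In one round, fix $T$, the set $B$ and the bits that this round does not assign, and apply Lemma~\ref{round} to $\Lambda_T$. The point at which $\Theta$ is evaluated is uniform on all previously unassigned coordinates, so it is independent of $B$ and $T$. We have $\Pr[U\subseteq B]=p^{|U|}$ for $|U|\le2d$. By Lemma~\ref{exchange}, if $p\le\lambda/(4Dd)$, the error of the round is at most
\[CD^2\Big(4(pd/\lambda)^2+\sum_{k\ge2}(2Dpd/\lambda)^k\Big)\le Cd^6p^2/\lambda^2 .\]
The total over all rounds is $O(\eps)$ for $p=\Theta\big(\eps\lambda^2/(d^6\ln(n/\eps))\big)$. Each round uses $O(d\log(n/p))$ bits.
\end{proof}

\section{PRGs with Small Error}\label{sec:small}

To prove Theorem~\ref{inner}(b) we fool the phases $e^{\mathrm iP}$, by induction on the degree. The argument combines the decomposition of Forbes and Kelley \cite{FK} with a Cauchy--Schwarz step that lowers the degree, in the spirit of \cite{Viola}.

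\begin{lemma}\label{phase}
There is an explicit PRG $G_{d,\delta}$ with error $\delta$ for the functions $e^{\mathrm iP}$, where $P$ is real of degree $d$. Its seed length is $(2\log(n/\delta))^{O(d^2)}$.
\end{lemma}
\begin{proof}
Use the scheme of Section~\ref{sec:poly} with $p=1/4$ and $O(\log(n/\delta))$ rounds. Let $k=C\log(n/\delta)$ and $\delta'=(2n)^{-2k}$. The set $B$ is $k$-wise independent. The string $z$ is $2k$-wise independent, and for $d>1$ it is multiplied coordinatewise by an independent output of $G_{d-1,\delta'}$. Since characters are phases of degree one, $z$ fools $z^Se^{\mathrm iQ(z)}$ with error $\delta'$ whenever $|S|\le2k$ and $\deg Q\le d-1$.

Consider one round, and let $f=e^{\mathrm iP}$ be restricted by the earlier rounds. For $|S|=k$ with $\max S=j$, let $f_S$ be the average of $x^Sf(x)$ over $x_1,\dots,x_j$. The part of $f$ of degree at least $k$ is the orthogonal sum $\sum_Sx^Sf_S$, so $\sum_S\|f_S\|^2\le1$.

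Average $f$ over the coordinates outside $B$. The terms of degree less than $k$ are fooled exactly. The rest is $\sum_jR_j$, where $A$ denotes the set of coordinates of $B$ after $j$ and
\[R_j(z)=\sum_{S\subseteq B,\ |S|=k,\ \max S=j}z^S\,\E_y\big[y^Sf(z_A,y)\big].\]
Here $y$ is uniform on the coordinates outside $A$.

The difference $P(z_A,y)-P(z_A,y')$ has degree at most $d-1$ in $z$. So $|R_j|^2$ is a sum of at most $n^{2k}$ averages of functions that $z$ fools. For uniform $u$ we have $\E R_j(u)=0$ and $\E|R_j(u)|^2\le\sum_{S\subseteq B}\|f_S\|^2$, and the last sum has mean at most $4^{-k}$ over $B$. Hence the error of the round is at most $n(4^{-k}+n^{2k}\delta')^{1/2}\le2n2^{-k}$, which is small enough.

Each step of the induction multiplies $\log(n/\delta)$ by $O(\log n)$, and multiplies the seed length by the number of rounds. This gives the stated bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{inner}(b)]
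By Cramer's rule we may take $P$ integer valued with $|P|\le W$ and $\log W=n^{O(d)}$. On $\{-W,\dots,W\}$, the function $\sign$ is a combination of characters of $\mathbb Z_{2W+1}$ whose coefficients have absolute sum $O(\log W)$. Apply Lemma~\ref{phase} with $\delta=\eps/n^{O(d)}$.
\end{proof}

\appendix
\section{The Lower Bound}

\begin{proof}[Proof of Theorem~\ref{lower}]
Let $H$ be the range of the generator, and let $N=\sum_{k\le d}\binom nk\ge(n/d)^d$. Let $q_1,q_2,\dots$ be an orthonormal basis of the degree $d$ polynomials that vanish on $H$. The function $\sum_jq_j^2$ is at most $N$ everywhere and has mean at least $N-|H|$. So it is positive on at least a $1-|H|/N$ fraction of the cube.

A generic combination $q$ of the $q_j$ is nonzero at all of these points. After possibly negating it, $q$ is negative on at least half of them. Then $\sign(q)=1$ on $H$, while $\E\,\sign(q(u))\le|H|/N$. Hence $|H|\ge(1-\eps)N\ge N/2$.
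\end{proof}

\end{document}
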